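\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Problem}[Thm]{Problem}

\newcommand{\NDH}{\mathrm{NDH}}
\newcommand{\RP}{\mathrm{RP}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Sil}{\mathbb{S}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\restr}{\mathbin{\upharpoonright}}
\newcommand{\bv}[1]{[\![\,#1\,]\!]}
\newenvironment{principle}[1]
 {\begin{list}{}{\setlength{\leftmargin}{4.5em}\setlength{\labelwidth}{3.5em}}
  \item[#1:]\itshape}
 {\end{list}}

\title{\bf Kaplansky's conjecture and\\ the size of the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Kaplansky's conjecture, which says that every homomorphism from
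an algebra $C(X)$ into a Banach algebra is continuous, is consistent with an
arbitrarily large continuum. We deduce the conjecture from a new principle
about Borel colorings of pairs. This principle is forced by side-by-side
products of Silver forcing, and it survives the addition of Cohen or random
reals.
\end{abstract}

\section{Introduction}\label{S1}

In \cite{kaplansky}, I.~Kaplansky proved that every algebra norm on $C(X)$,
the algebra of continuous complex functions on a compact Hausdorff space $X$,
dominates the uniform norm. The statement that the two norms are always
equivalent is known as Kaplansky's conjecture. It amounts to the following.

\begin{principle}{$\NDH$}
For every compact Hausdorff space $X$, every algebra homomorphism from $C(X)$
into a Banach algebra is continuous.
\end{principle}

H.~G.~Dales \cite{dales} and J.~Esterle \cite{esterle} refuted $\NDH$ under
$\CH$, while R.~Solovay and W.~H.~Woodin proved it consistent. Woodin's model,
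presented in \cite{dw}, satisfies Martin's Axiom and $2^{\aleph_0}=\aleph_2$.
$\NDH$ also follows from the Proper Forcing Axiom (see \cite{todorcevic}),
which again gives $2^{\aleph_0}=\aleph_2$. On the other side, Woodin
\cite{woodin} showed that $\NDH$ fails after adding $\aleph_2$ Cohen reals to a
model of $\CH$, and B.~Dumas \cite{dumas} used a morass to obtain its failure
with $2^{\aleph_0}=\aleph_3$. As far as we know, it has remained open whether
$\NDH$ itself is consistent with $2^{\aleph_0}>\aleph_2$, and also whether it is
consistent with $\mathfrak d=\aleph_1$.

We answer both questions positively. Assume $\CH$ and let
$\kappa=\kappa^{\aleph_0}\geq\aleph_2$. Then the countable support product of
$\kappa$ copies of Silver forcing forces
\[
 \NDH\ +\ 2^{\aleph_0}=\kappa\ +\ \mathrm{cof}(\mathcal N)=\aleph_1 .
\]
So $\NDH$ puts no restriction on the value of the continuum other than the
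failure of $\CH$. The proof uses neither iterated forcing nor gaps. In section
\ref{S3} we formulate a combinatorial statement, the Reversal Principle
($\RP$), and in section \ref{S4} we show that it implies $\NDH$. In section
\ref{S5} we prove that $\RP$ holds in the Silver extension. In section \ref{S6}
we show that Cohen and random reals preserve it. This gives further models of
$\NDH$, including one where the continuum is real-valued measurable.

The method is taken from S.~Fuchino's proof \cite{fuchino} of the Homogeneity
Principle ($\HP$) in side-by-side products, which builds on Juh\'asz, Soukup
and Szentmikl\'ossy \cite{jss} and, ultimately, on Kunen \cite{kunen-thesis}.
There a long sequence of names for reals is thinned out to a $\Delta$-system of
isomorphic names, and a condition which decides a definable property of one
tuple of these reals is copied to other tuples. This alone cannot give $\NDH$,
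since $\HP$ holds in the Cohen model. We copy \emph{two different} conditions.
They agree on the root and decide a Borel coloring in the same way, but they
order the generic reals in opposite ways. The closest precedent is the theorem
of D.~Chodounsk\'y and O.~Guzm\'an \cite{cg} that Silver products destroy all
P-points, where isomorphic Silver conditions are likewise extended in
conflicting ways. The passage from norms to orders in section \ref{S4} is due
to Woodin.

\section{Preliminaries}\label{S2}

For $s,t\in\omega^\omega$ we write $s<^*t$ if $s(n)<t(n)$ for all but finitely
many $n$. For sets, $=^*$ is equality modulo a finite set. All ultrafilters are
nonprincipal ultrafilters on $\omega$. If $U$ is an ultrafilter, $s<_Ut$ means
$\{n:s(n)<t(n)\}\in U$. If $h\in\omega^\omega$ tends to infinity along $U$,
then $h(U)=\{D\subseteq\omega:h^{-1}[D]\in U\}$ is again a nonprincipal
ultrafilter. Banach algebras are complex, and $c_0$ is the algebra of complex
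sequences tending to $0$.

We need one fact from the theory of Banach algebras. It comes from the work of
Bade and Curtis \cite{bc} and Johnson \cite{johnson}; see
\cite[Chapter~1]{dw}.

\begin{Thm}[Bade--Curtis, Johnson]\label{johnson}
If $\NDH$ fails, then there are an ultrafilter $U$, a Banach algebra $A$ and a
nonzero homomorphism $\theta:c_0\to A$ such that $\theta(a)=0$ whenever
$\{k:a(k)=0\}\in U$.
\end{Thm}

We also use the $\Delta$-system lemma in the following form (see
\cite{kunen}). If $\lambda=(2^{\aleph_0})^+$ and $S_\alpha$, $\alpha<\lambda$,
are countable sets, then there are $Z\in[\lambda]^\lambda$ and $R$ such that
$S_\alpha\cap S_\beta=R$ for all distinct $\alpha,\beta\in Z$.

For forcing we follow \cite{kunen}, and for descriptive set theory
\cite{kechris}. The ground model is $V$. A Borel set or function coded in $V$
and its reinterpretation in a generic extension are denoted by the same letter.
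The statement that a given Borel function has a given constant value on a given
closed set is $\mathbf\Pi^1_1$, and so is absolute.

A \emph{Silver condition} is a partial function from $\omega$ to $2$ whose
domain has infinite complement. For a nonempty set $I$, let $\Sil_I$ consist of
all families $p=\langle p(\alpha):\alpha\in I\rangle$ of Silver conditions for
which $\supp(p)=\{\alpha:p(\alpha)\neq\emptyset\}$ is countable. We also view
$p$ as a partial function on $I\times\omega$, and put $q\leq p$ if
$q\supseteq p$. A generic filter $G$ yields a point
$g=\bigcup G\in(2^\omega)^I$, whose $\alpha$-th coordinate is denoted by
$g_\alpha$. For countable $I$ we put $[p]=\{z\in(2^\omega)^I:p\subseteq z\}$.

\section{Reversal Principle}\label{S3}

For $x,y\in2^\omega$ and $n\in\omega$, let
\[
 v_n(x)=\sum_{i<n}x(i)2^i,\qquad L(x,y)=\{n\in\omega:v_n(x)<v_n(y)\}.
\]
Thus $n\in L(x,y)$ if and only if $x$ and $y$ differ somewhere below $n$, and
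$y(i)=1$ at the \emph{last} $i<n$ where they differ. (Comparison by last
differences is familiar from Kanovei's work \cite{kanovei} on Borel orders which
cannot be linearized.) We have $L(x,x)=\emptyset$, and
$L(y,x)=^*\omega\setminus L(x,y)$ for $x\neq y$. Hence each ultrafilter $U$
defines a strict linear order on $2^\omega$ by
\[
 x\lhd_Uy\iff L(x,y)\in U .
\]
The \emph{Reversal Principle} is the following statement.

\begin{principle}{$\RP$}
For every function $f:2^\omega\to\omega^\omega$ and every Borel coloring
$c:\omega^\omega\times\omega^\omega\to\omega$, there are
$x,y,x',y'\in2^\omega$ such that
\begin{enumerate}
\item[\rm(r0)] $c(f(x),f(y))=c(f(x'),f(y'))$, and
\item[\rm(r1)] $L(x',y')=^*\omega\setminus L(x,y)$.
\end{enumerate}
\end{principle}

No regularity is required of $f$. Every Polish space is Borel isomorphic to a
Borel subset of $\omega^\omega$, so $\RP$ implies the same statement for any
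Polish space in place of $\omega^\omega$.

\begin{Lemma}\label{orders}
Assume $\RP$. Let $U$ be an ultrafilter, $Y$ a Polish space, and $\prec$ an
asymmetric Borel relation on $Y$.
\begin{enumerate}
\item[\rm(1)] There are no $f:2^\omega\to Y$ and Borel $B\subseteq Y^2$ such
that $x\lhd_Uy\Leftrightarrow(f(x),f(y))\in B$ for all $x,y$.
\item[\rm(2)] There is no $f:2^\omega\to Y$ such that $x\lhd_Uy$ implies
$f(x)\prec f(y)$.
\item[\rm(3)] If $h\in\omega^\omega$ tends to infinity along $U$, there is no
map $\Phi$ from $\{a\in\omega^\omega:a<_Uh\}$ to $Y$ such that $a<_Ua'$ implies
$\Phi(a)\prec\Phi(a')$. In particular, no initial segment of $\omega^\omega/U$
with a nonstandard element embeds into $(\omega^\omega,<^*)$ or into
$\mathcal P(\omega)/\mathrm{fin}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1): Apply $\RP$ to $f$ and the characteristic function of $B$. By (r0), the
sets $L(x,y)$ and $L(x',y')$ are both in $U$ or both outside $U$. This
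contradicts (r1).

(2): Since $\lhd_U$ is linear and $\prec$ is asymmetric, such an $f$ would
satisfy $x\lhd_Uy\Leftrightarrow f(x)\prec f(y)$. This contradicts (1).

(3): Let $m(k)=\lfloor\log_2\max\{h(k),1\}\rfloor$ and
$a_x(k)=v_{m(k)}(x)$. Then $a_x<_Uh$, and $x\lhd_{m(U)}y$ implies $a_x<_Ua_y$.
So $x\mapsto\Phi(a_x)$ would contradict (2) for the ultrafilter $m(U)$.
\end{proof}

The next lemma shows that the models of $\RP$ differ from the earlier models of
$\NDH$.

\begin{Lemma}\label{ma}
$\MA$, and in particular $\CH$, implies $\neg\RP$.
\end{Lemma}

\begin{proof}
Kunen \cite{kunen-thesis} showed that under $\MA$ every subset of
$2^\omega\times2^\omega$ belongs to the $\sigma$-algebra generated by arbitrary
rectangles. Given an ultrafilter $U$, there are therefore sets
$A_n\subseteq2^\omega$ such that $\lhd_U$ is in the $\sigma$-algebra generated
by the sets $A_n\times A_m$. Let $f(x)=\{n:x\in A_n\}$. Then $\lhd_U$ is the
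preimage under $f\times f$ of a Borel subset of $\mathcal P(\omega)^2$. By
Lemma~\ref{orders},\,(1), $\RP$ fails.
\end{proof}

When forcing $\RP$, we may ignore the parameters of the coloring.

\begin{Lemma}\label{ground}
Let $V[G]$ be a generic extension with the same $\omega_1$ as $V$. Suppose that
the conclusion of $\RP$ holds in $V[G]$ for all $f\in V[G]$ and all $c$ coded
in $V$. Then $\RP$ holds in $V[G]$.
\end{Lemma}

\begin{proof}
Let $f,c\in V[G]$ be given. Choose $\xi<\omega_1$ such that all the sets
$c^{-1}(l)$ are $\mathbf\Sigma^0_\xi$. Carry out in $V$ the usual recursive
construction of a universal $\mathbf\Sigma^0_\xi$ set
$\mathcal U\subseteq2^\omega\times(\omega^\omega)^2$ \cite[22.3]{kechris}. The
resulting code describes the same construction in $V[G]$, so $\mathcal U$ is
universal there too. Choose $d\in(2^\omega)^\omega$ such that $c^{-1}(l)$ is
the section $\mathcal U_{d(l)}$ for every $l$.

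Identify $Y=(2^\omega)^\omega\times\omega^\omega$ with $\omega^\omega$ by a
homeomorphism coded in $V$. For $(e,s),(e',s')\in Y$, let $c^*((e,s),(e',s'))$
be the least $l$ with $(s,s')\in\mathcal U_{e(l)}$, or $0$ if there is none.
This Borel coloring is coded in $V$. With $f^*(x)=(d,f(x))$ we have
$c^*(f^*(x),f^*(y))=c(f(x),f(y))$ for all $x,y$. Now apply the hypothesis to
$f^*$ and $c^*$.
\end{proof}

\section{Automatic continuity}\label{S4}

\begin{Thm}\label{rp-ndh}
$\RP$ implies $\NDH$.
\end{Thm}

Woodin showed that a discontinuous homomorphism gives an embedding of a
nonstandard initial segment of some $\omega^\omega/U$ into
$(\omega^\omega,<^*)$ \cite[Chapter~3]{dw}. So the theorem follows from
Lemma~\ref{orders},\,(3). For completeness we give his argument in the form
needed here.

\begin{proof}
Suppose that $\NDH$ fails, and take $U$ and $\theta$ from
Theorem~\ref{johnson}. Two members of $c_0$ which agree on a set in $U$ have
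the same image under $\theta$.

Let $d\in c_0$. Changing finitely many terms, we can make the uniform norm of
$d$ as small as we like without changing $\theta(d)$. A homomorphism does not
increase the spectral radius, so $\theta(d)$ has spectral radius $0$. Hence
\begin{equation}\label{quasi}
 \lim_{n\to\infty}\|\theta(d)^n\|=0\qquad\text{for every }d\in c_0 .
\end{equation}

Fix $b\in c_0$ with $\theta(b)\neq0$. Let $h(k)$ be the largest $m\leq k$ such
that $|b(k)|\leq2^{-4^m}$, or $0$ if there is none. Then $h(k)\to\infty$, and
$|b(k)|\leq2^{-4^{h(k)}}$ for all but finitely many $k$. For $x\in2^\omega$ put
\[
 a_x(k)=2^{-h(k)\,(1+v_{h(k)}(x))}.
\]
Then $2^{-h(k)2^{h(k)}}\leq a_x(k)\leq2^{-h(k)}$. So $a_x\in c_0$, and
$b/a_x^n\in c_0$ for every $n\geq1$, because $nm2^m-4^m\to-\infty$ as
$m\to\infty$. From $\theta(b)=\theta(a_x)^n\,\theta(b/a_x^n)$ we get
\begin{equation}\label{nonzero}
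 \theta(a_x)^n\neq0\qquad\text{for every }n\geq1 .
\end{equation}

Suppose that $x\lhd_{h(U)}y$. This means that $D=h^{-1}[L(x,y)]$ is in $U$.
Define $d(k)=a_y(k)/a_x(k)$ for $k\in D$, and $d(k)=0$ otherwise. Then
$0\leq d(k)\leq2^{-h(k)}$, so $d\in c_0$. Also $a_y$ and $a_xd$ agree on $D$.
By (\ref{quasi}) and (\ref{nonzero}), for all sufficiently large $n$,
\[
 \|\theta(a_y)^n\|\leq\|\theta(a_x)^n\|\,\|\theta(d)^n\|<\|\theta(a_x)^n\| .
\]
Define $f:2^\omega\to\mathbb R^\omega$ by $f(x)(n)=\|\theta(a_x)^{n+1}\|$, and
let $s\prec t$ mean that $t(n)<s(n)$ for all but finitely many $n$. This
relation is Borel and asymmetric, and we have shown that $x\lhd_{h(U)}y$
implies $f(x)\prec f(y)$. By Lemma~\ref{orders},\,(2), $\RP$ fails.
\end{proof}

\section{Side-by-side products of Silver forcing}\label{S5}

\begin{Thm}\label{main}
If $\kappa>2^{\aleph_0}$, then $\Sil_\kappa$ forces $\RP$, and hence $\NDH$.
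\end{Thm}

The proof needs three lemmas. The first two are standard.

\begin{Lemma}\label{fusion}
Let $p\in\Sil_I$, and let the sets $D_n\subseteq\Sil_I$, $n\in\omega$, be open
and dense below $p$. Then there are $q\leq p$ and sets
$K_n\subseteq(I\times\omega)\setminus\dom(q)$ with $|K_n|=n$ such that
$q\cup\sigma\in D_n$ for all $n$ and all $\sigma:K_n\to2$.
\end{Lemma}

\begin{proof}
We construct $p=p_0\geq p_1\geq\cdots$ and
$\emptyset=K_0\subseteq K_1\subseteq\cdots$ with $K_n\cap\dom(p_n)=\emptyset$.
Given $p_n$ and $K_n$, list the functions from $K_n$ to $2$ as $\sigma_i$,
$i<2^n$. Put $r_0=p_n$. Given $r_i$, choose $s_i\leq r_i\cup\sigma_i$ in $D_n$
and put $r_{i+1}=s_i\setminus\sigma_i$. Let $p_{n+1}=r_{2^n}$. Then
$p_{n+1}\cup\sigma_i\leq s_i$ for every $i$. Obtain $K_{n+1}$ by adding to
$K_n$ one new point $(\alpha_n,k)\notin\dom(p_{n+1})$.

By bookkeeping, arrange that each member of the countable set
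$\bigcup_n\supp(p_n)$ occurs as $\alpha_n$ infinitely often. Then
$q=\bigcup_np_n$ is a condition, since its domain misses every $K_n$. It has
the required property.
\end{proof}

\begin{Lemma}\label{reading}
Let $p\in\Sil_I$.
\begin{enumerate}
\item[\rm(1)] If $\dot s$ is a name for an $\omega$-sequence of ordinals, then
there are $q\leq p$ and sets $W_n$ with $|W_n|\leq2^n$ such that $q$ forces
$\dot s(n)\in W_n$ for all $n$. In particular, $\Sil_I$ preserves $\omega_1$.
\item[\rm(2)] If $\dot s$ is a name for a member of $\omega^\omega$, then there
are $q\leq p$, a countable $S\subseteq I$ containing $\supp(q)$, and a
continuous $F:(2^\omega)^S\to\omega^\omega$ such that
$q\Vdash\dot s=F(\dot g\restr S)$.
\item[\rm(3)] If $I$ is countable and $\gamma:(2^\omega)^I\to\omega$ is Borel,
then $\gamma$ is constant on $[q]$ for some $q\leq p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1), (2): Apply Lemma~\ref{fusion} to the sets $D_n$ of conditions deciding
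$\dot s(n)$. The conditions $q\cup\sigma$, for $\sigma:K_n\to2$, form a maximal
antichain below $q$. This gives (1). For (2), take a countable
$S\supseteq\supp(q)$ such that $S\times\omega$ contains all the $K_n$, and let
$F(z)(n)$ be the value of $\dot s(n)$ decided by $q\cup(z\restr K_n)$.

(3): Call $B\subseteq(2^\omega)^I$ \emph{settled} if every condition has an
extension $q$ with $[q]\subseteq B$ or $[q]\cap B=\emptyset$. Clopen sets are
settled, and so are complements of settled sets. If $B_n$, $n\in\omega$, are
settled, then
\begin{equation}\label{alt}
 \begin{array}{l}
 \text{every $r\in\Sil_I$ has an extension $q$ such that either}\\
 \text{$[q]\subseteq B_n$ for some $n$, or }[q]\cap\bigcup_nB_n=\emptyset .
 \end{array}
\end{equation}
Indeed, if no $q\leq r$ satisfies the first alternative, then each set
$D_n=\{q:[q]\cap B_n=\emptyset\}$ is open and dense below $r$. The condition
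$q\leq r$ given by Lemma~\ref{fusion} satisfies the second alternative, since
for each $n$ the set $[q]$ is the union of the sets $[q\cup\sigma]$, for
$\sigma:K_n\to2$.

It follows that all Borel sets are settled. Now apply (\ref{alt}) to $r=p$ and
$B_n=\gamma^{-1}(n)$. The second alternative is impossible because
$[q]\neq\emptyset$.
\end{proof}

The third lemma produces two extensions of a given Silver condition such that
the set $L(x,y)$ is the same for all reals $x$, $y$ extending them. This set is
controlled by a real $u$, and changing one bit of $u$ complements it modulo a
finite set. We use partial sums modulo $2$, as in the familiar proof that
ultrafilters are not Silver measurable.

Let $e$ be a Silver condition, and let $k_0<k_1<\cdots$ enumerate
$\omega\setminus\dom(e)$. For $u\in2^\omega$ put
$s_j(u)=u(0)+\cdots+u(j)\bmod2$. For partial or total functions $a,b$ from
$\omega$ to $2$, define $X_e(a,u)$ and $Y_e(b,u)$ as the extensions of $e$
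given by the following table, for all $j\in\omega$:
\[
 \begin{array}{c|ccc}
            & k_{3j}   & k_{3j+1} & k_{3j+2}\\ \hline
 X_e(a,u)   & 1-s_j(u) & a(j)     & 1-s_j(u)\\
 Y_e(b,u)   & s_j(u)   & s_j(u)   & b(j)
 \end{array}
\]
The entries $a(j)$ and $b(j)$ are left undefined when $j\notin\dom(a)$ or
$j\notin\dom(b)$, respectively.

\begin{Lemma}\label{coding}\mbox{}
\begin{enumerate}
\item[\rm(1)] If $a$ is a Silver condition, then so is $X_e(a,u)$. The members
of $2^\omega$ extending it are exactly the reals $X_e(\bar a,u)$ with
$a\subseteq\bar a\in2^\omega$. The same holds for $Y_e$.
\item[\rm(2)] If $a,b,a',b',u,u'\in2^\omega$, and $u$ and $u'$ differ at
exactly one place, then
\[
 L(X_e(a',u'),Y_e(b',u'))=^*\omega\setminus L(X_e(a,u),Y_e(b,u)).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) is immediate from the table.

(2): Put $x=X_e(a,u)$ and $y=Y_e(b,u)$, and let $k_{3j}<n\leq k_{3j+3}$. The
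reals $x$ and $y$ agree on $\dom(e)$ and differ at $k_{3j}$. So the last $i<n$
at which they differ is one of $k_{3j}$, $k_{3j+1}$, $k_{3j+2}$. In the first
two cases $y(i)=s_j(u)$. In the third case $x(i)=1-s_j(u)$, so again
$y(i)=s_j(u)$. Therefore
\[
 n\in L(x,y)\iff s_j(u)=1 .
\]
The same holds for $a',b',u'$. If $u$ and $u'$ differ just at $m$, then
$s_j(u')=1-s_j(u)$ for all $j\geq m$. So the two sets are complementary above
$k_{3m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{ground} and Lemma~\ref{reading},\,(1), it is enough to treat
colorings coded in $V$. Let $c$ be such a coloring, let $\dot f$ be a name for
a function from $2^\omega$ to $\omega^\omega$, and let $p\in\Sil_\kappa$. We
shall find $q\leq p$ which forces that four of the generic reals satisfy (r0)
and (r1).

\medskip\noindent\emph{Isomorphic names.}
Let $\lambda=(2^{\aleph_0})^+\leq\kappa$. For each $\alpha<\lambda$,
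Lemma~\ref{reading},\,(2) gives $p_\alpha\leq p$, a countable
$S_\alpha\subseteq\kappa$ containing $\supp(p_\alpha)$, and a continuous
$F_\alpha$ such that
\[
 p_\alpha\Vdash\dot f(\dot g_\alpha)=F_\alpha(\dot g\restr S_\alpha).
\]
We may assume that $\alpha\in S_\alpha$. Choose $Z\in[\lambda]^\lambda$ such
that the sets $S_\alpha$, $\alpha\in Z$, form a $\Delta$-system with root $R$,
and $Z\cap R=\emptyset$. Shrinking $Z$, we may assume that the sets
$T_\alpha=S_\alpha\setminus(R\cup\{\alpha\})$ all have the same size. Fix a
countable set $T$ and bijections $\iota_\alpha:T\to T_\alpha$.

By means of $\iota_\alpha$, regard $p_\alpha$ as a triple consisting of a
family of Silver conditions indexed by $R$, a single Silver condition, and a
family indexed by $T$. In the same way regard $F_\alpha$ as a function on
$(2^\omega)^R\times2^\omega\times(2^\omega)^T$. There are only $2^{\aleph_0}$
such triples and continuous functions. So there are distinct
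$\alpha_0,\alpha_1,\alpha_2,\alpha_3\in Z$, a triple $(p^R,e,p^T)$ and a
continuous $F$ such that, for each $\alpha\in\{\alpha_0,\ldots,\alpha_3\}$,
\begin{gather}
 p_\alpha\restr R=p^R,\qquad p_\alpha(\alpha)=e,\qquad
 p_\alpha\circ\iota_\alpha=p^T,\label{same}\\
 p_\alpha\Vdash\dot f(\dot g_\alpha)
   =F(\dot g\restr R,\ \dot g_\alpha,\ \dot g\circ\iota_\alpha).\label{read}
\end{gather}

\medskip\noindent\emph{An auxiliary product.}
Let $J$ be the disjoint union of $R$, two copies of $T$, and three more points.
Write the points of $(2^\omega)^J$ as $(\rho,\tau_0,\tau_1,a,b,u)$, where
$\rho\in(2^\omega)^R$, $\tau_0,\tau_1\in(2^\omega)^T$ and $a,b,u\in2^\omega$.
Write the conditions in $\Sil_J$ in the same way. Define a Borel function
$\gamma:(2^\omega)^J\to\omega$ by
\[
 \gamma(\rho,\tau_0,\tau_1,a,b,u)
  =c\bigl(F(\rho,X_e(a,u),\tau_0),\ F(\rho,Y_e(b,u),\tau_1)\bigr).
\]
By Lemma~\ref{reading},\,(3), there are $l\in\omega$ and a condition
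\[
 w=(q^R,q^0,q^1,a^*,b^*,u^*)\ \leq\
 (p^R,p^T,p^T,\emptyset,\emptyset,\emptyset)
\]
in $\Sil_J$ such that $\gamma$ has the constant value $l$ on $[w]$. As $u^*$ is
a Silver condition, we can choose $u_0,u_1\in2^\omega$ which extend $u^*$ and
differ at exactly one place.

\medskip\noindent\emph{Two copies over one root.}
Define $q\in\Sil_\kappa$ by $q\restr R=q^R$ and, for $i<2$,
\[
 \begin{array}{ll}
 q(\alpha_{2i})=X_e(a^*,u_i),\qquad
   & q\circ\iota_{\alpha_{2i}}=q^0,\\[2pt]
 q(\alpha_{2i+1})=Y_e(b^*,u_i),\qquad
   & q\circ\iota_{\alpha_{2i+1}}=q^1,
 \end{array}
\]
all other coordinates being empty. The four sets $S_{\alpha_j}\setminus R$ are
pairwise disjoint, so by Lemma~\ref{coding},\,(1) this defines a condition. By
(\ref{same}), it extends each of $p_{\alpha_0},\ldots,p_{\alpha_3}$, and hence
it extends $p$.

Let $G$ be generic with $q\in G$, and let $f$ be the interpretation of
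$\dot f$. Work in $V[G]$ and fix $i<2$. By Lemma~\ref{coding},\,(1), there are
$a_i,b_i\in2^\omega$ extending $a^*$ and $b^*$, respectively, such that
\[
 g_{\alpha_{2i}}=X_e(a_i,u_i),\qquad g_{\alpha_{2i+1}}=Y_e(b_i,u_i).
\]
The point
\[
 z_i=(g\restr R,\ g\circ\iota_{\alpha_{2i}},\ g\circ\iota_{\alpha_{2i+1}},\
 a_i,\ b_i,\ u_i)
\]
belongs to $[w]$. By absoluteness, $\gamma$ still has the constant value $l$ on
$[w]$ in $V[G]$. So (\ref{read}) gives
\[
 c\bigl(f(g_{\alpha_{2i}}),f(g_{\alpha_{2i+1}})\bigr)=\gamma(z_i)=l .
\]
This holds for both values of $i$. On the other hand,
Lemma~\ref{coding},\,(2) gives
\[
 L(g_{\alpha_2},g_{\alpha_3})=^*\omega\setminus L(g_{\alpha_0},g_{\alpha_1}).
\]
Thus $g_{\alpha_0},g_{\alpha_1},g_{\alpha_2},g_{\alpha_3}$ satisfy (r0) and
(r1). So $\RP$ is forced, and $\NDH$ follows by Theorem~\ref{rp-ndh}.
\end{proof}

\begin{Cor}\label{large}
Assume $\CH$, and let $\kappa=\kappa^{\aleph_0}\geq\aleph_2$. Then
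$\Sil_\kappa$ preserves cofinalities and forces
\[
 \RP\ +\ \NDH\ +\ 2^{\aleph_0}=\kappa\ +\ \mathrm{cof}(\mathcal N)=\aleph_1 .
\]
\end{Cor}

\begin{proof}
Among any $\aleph_2$ conditions there are $\aleph_2$ whose supports form a
$\Delta$-system. By $\CH$, two of these agree on the root, and so are
compatible. Hence $\Sil_\kappa$ has the $\aleph_2$-cc. Together with
Lemma~\ref{reading},\,(1), this shows that cofinalities are preserved.

The reals $g_\alpha$ are distinct, and by Lemma~\ref{reading},\,(2) the
extension has at most $\kappa^{\aleph_0}=\kappa$ reals. By
Lemma~\ref{reading},\,(1), every member of $\omega^\omega$ in the extension is
captured by one of the $\aleph_1$ ground model slaloms of width $2^n$. This
gives $\mathrm{cof}(\mathcal N)=\aleph_1$ by Bartoszy\'nski's characterization
\cite[Section~2.3]{bj}. Theorem~\ref{main} gives $\RP$ and $\NDH$.
\end{proof}

Over a model of GCH, the corollary applies to every $\kappa\geq\aleph_2$ of
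uncountable cofinality, for instance to $\aleph_3$ and to $\aleph_{\omega_1}$.
In these models all the cardinals of Cicho\'n's diagram, including
$\mathfrak d$, equal $\aleph_1$. Starting instead from $\CH$ and
$2^{\aleph_1}>\kappa$, we see that $\NDH$ is also consistent with
$2^{\aleph_0}<2^{\aleph_1}$.

\section{Cohen and random reals}\label{S6}

For an infinite set $I$, let $\mathbb B_I$ be either the category algebra or
the measure algebra of $2^I$, and let $\dot r$ name the generic point of $2^I$.
Accordingly, \emph{small} means meager or null. The product measure is denoted
by $\mu$.

\begin{Thm}\label{preserve}
If $\RP$ holds, then $\mathbb B_I$ forces $\RP$.
\end{Thm}

The proof is a Borel version of the known fact that $\mathbb B_I$ is
$\sigma$-linked when $|I|\leq2^{\aleph_0}$; for the measure algebra, see Dow
and Stepr\=ans \cite{ds}.

\begin{proof}
Let $p\in\mathbb B_I$ be nonzero, let $\dot f$ name a function from $2^\omega$
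to $\omega^\omega$, and let $c$ be a Borel coloring coded in $V$. By
Lemma~\ref{ground}, it suffices to find $x,y,x',y'\in V$ satisfying (r1), and a
nonzero condition below $p$ which forces (r0) for them.

\medskip\noindent\emph{Coding the names.}
Every Borel set differs from a $G_\delta$ set by a small set. Using a universal
$G_\delta$ set, we therefore obtain a Borel function
$H:2^\omega\times2^\omega\to\omega^\omega$ such that every Borel function from
$2^\omega$ to $\omega^\omega$ agrees with some $H(d,\cdot)$ outside a small
set. So for each $x\in2^\omega$ we can choose an injection $s_x:\omega\to I$
and $d_x\in2^\omega$ with
\[
 \Vdash\dot f(x)=H(d_x,\dot r\circ s_x).
\]
Choose also an injection $s_*:\omega\to I$ and a Borel set
$P\subseteq2^\omega$ with $p=\bv{\dot r\circ s_*\in P}$. At most
$2^{\aleph_0}$ members of $I$ occur in the ranges of these injections. Renaming
them, we may assume that they are elements of $2^\omega$. Then
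$f^*(x)=(s_x,d_x)$ belongs to the Polish space $Y$ of all pairs $(s,d)$, where
$s\in(2^\omega)^\omega$ is injective and $d\in2^\omega$.

\medskip\noindent\emph{A coloring of $Y^2$.}
Let $(s,d),(s',d')\in Y$. Interleave the sequences $s_*,s,s'$ and delete
repetitions, obtaining an injective $t\in(2^\omega)^\omega$. Write
$s_*=t\circ i_*$, $s=t\circ i$ and $s'=t\circ i'$, where
$i_*,i,i'\in\omega^\omega$. All these objects are Borel functions of $(s,s')$.
For $l\in\omega$ let
\[
 E_l=\bigl\{z\in2^\omega:\ z\circ i_*\in P\text{ and }
       c\bigl(H(d,z\circ i),H(d',z\circ i')\bigr)=l\bigr\}.
\]
If $(s,d)=f^*(x)$ and $(s',d')=f^*(y)$, then
\begin{equation}\label{value}
 \bv{\dot r\circ t\in E_l}=p\wedge\bv{c(\dot f(x),\dot f(y))=l}.
\end{equation}
The union of the sets $E_l$ is $\{z:z\circ i_*\in P\}$, which is not small. Let
$l$ be least such that $E_l$ is not small. There are $n\in\omega$ and a
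nonempty $C\subseteq2^n$ such that the clopen set
$\widehat C=\{z:z\restr n\in C\}$ satisfies
\begin{equation}\label{approx}
 \widehat C\setminus E_l\text{ is meager,}\qquad\text{respectively}\qquad
 \mu(\widehat C\setminus E_l)<\tfrac12\,\mu(\widehat C)^2 .
\end{equation}
Take the first such pair $(n,C)$ in a fixed enumeration. Let $m$ be least such
that the strings $t(j)\restr m$, $j<n$, are distinct, and put
\[
 c^*\bigl((s,d),(s',d')\bigr)
   =\bigl(l,\ n,\ C,\ m,\ \langle t(j)\restr m:j<n\rangle\bigr).
\]
This coloring takes countably many values. It is Borel because the relation
$z\in E_l$ is Borel in $(s,d,s',d',z)$, and the category and the measure of the
sections of a Borel set are Borel functions of the parameter
\cite[16.1 and 17.25]{kechris}.

\medskip\noindent\emph{Compatibility.}
Apply $\RP$ in $V$ to $f^*$ and $c^*$. We obtain pairs $(x,y)$ and $(x',y')$
which satisfy (r1) and have the same color, beginning with $l,n,C,m$. Let $t$
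and $t'$ be the sequences associated with these two pairs. If $j,j'<n$ and
$t(j)=t'(j')$, then $t(j)\restr m=t'(j')\restr m=t(j')\restr m$, and so $j=j'$.
Put
\[
 D=\bv{\dot r\circ t\in\widehat C},\qquad
 D'=\bv{\dot r\circ t'\in\widehat C}.
\]
Let $Q$ and $Q'$ be the Boolean values (\ref{value}) for $(x,y)$ and $(x',y')$.
If $Q\wedge Q'\neq0$, then this is a condition below $p$ forcing (r0), and we
are done.

In the category case, (\ref{approx}) gives $D\leq Q$ and $D'\leq Q'$. For any
$\sigma\in C$, the assignments $t(j)\mapsto\sigma(j)$ and
$t'(j)\mapsto\sigma(j)$, $j<n$, are compatible. Hence $D\wedge D'\neq0$.

In the measure case, condition on the values of $\dot r$ at those $t(j)$,
$j<n$, for which $t(j)=t'(j)$. Then $D$ and $D'$ are conditionally independent,
and they have the same conditional probability $\varphi$. Hence
\[
 \mu(D\wedge D')=\int\varphi^2\,d\mu\ \geq\ \Bigl(\int\varphi\,d\mu\Bigr)^2
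 =\mu(\widehat C)^2 .
\]
By (\ref{approx}), both $D\setminus Q$ and $D'\setminus Q'$ have measure less
than $\frac12\mu(\widehat C)^2$. So $\mu(Q\wedge Q')>0$.
\end{proof}

\begin{Cor}
Assume $\CH$, and let $\kappa=\kappa^{\aleph_0}\geq\aleph_2$. Each of the
following holds in a generic extension which preserves cofinalities.
\begin{enumerate}
\item[\rm(a)] $\NDH\ +\ \mathrm{cov}(\mathcal M)=2^{\aleph_0}=\kappa$.
\item[\rm(b)] $\NDH\ +\ \mathrm{cov}(\mathcal N)=2^{\aleph_0}=\kappa$.
\item[\rm(c)] $\NDH\ +\ $``$\,2^{\aleph_0}=\kappa$ is real-valued
measurable'', provided that $\kappa$ is measurable in $V$.
\end{enumerate}
\end{Cor}

\begin{proof}
First force with $\Sil_{\omega_2}$. By Corollary~\ref{large}, the extension
satisfies $\RP$ and $2^{\aleph_0}=\aleph_2$. By Lemma~\ref{reading},\,(1), it
still satisfies $\kappa^{\aleph_0}=\kappa$. Next add $\kappa$ Cohen reals for
(a), or $\kappa$ random reals for (b) and (c). Theorems~\ref{preserve} and
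\ref{rp-ndh} give $\NDH$, and the values of the cardinals are the usual ones.
For (c), $\kappa$ remains measurable after the first step by the
L\'evy--Solovay theorem, and the second step makes it real-valued measurable by
Solovay's theorem \cite[Chapters~21 and~22]{jech}.
\end{proof}

We close with two questions which the argument leaves open. By Lemma~\ref{ma},
the first cannot be answered by means of $\RP$. The second is suggested by the
fact that Lemma~\ref{coding} relies on the uniformity of Silver conditions.

\begin{Problem}
Is $\NDH$ consistent with $\MA\ +\ 2^{\aleph_0}>\aleph_2$?
\end{Problem}

\begin{Problem}
Does $\NDH$ hold after forcing over a model of $\CH$ with the countable support
product of $\aleph_2$ copies of Sacks forcing?
\end{Problem}

\end{document}
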